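\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{claim}[theorem]{\sc Claim}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{remark}{\sc Remark}
\newtheorem{assumption}{\sc Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\lag}{\operatorname{lag}}
\newcommand{\MMS}{\operatorname{MMS}}

\title{Maximin Shares with Many Agents:\\ The Gap Is $\Theta(1/\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the division of indivisible goods among $n$ agents with additive valuations. Let $\delta_n$ be the fraction of her maximin share that some agent must give up in the worst case. Recent work shows that $\delta_n\to0$ and that $\delta_n=\Omega(1/\log n)$. We prove that $\delta_n=O(1/\log n)$, which determines the rate. The proof begins with a fractional relaxation over the upper sets of a common ranking. If the relaxation has a little slack, iterative rounding gives the allocation. Otherwise it yields approximate equilibrium prices, and these prices simplify the valuations enough for us to construct the allocation from them.
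\end{abstract}

\section{Introduction}

When course seats, inherited objects or other indivisible goods are divided among equally entitled agents, an exactly proportional outcome is often impossible. The maximin share (MMS) of \citet{budish} is a benchmark that allows for this. It is the value an agent can secure by splitting the goods into $n$ bundles and keeping the worst one. Even for additive valuations, there may be no allocation that gives all agents their shares \citep{kpw}.

The usual remedy is to promise a constant fraction of the share, such as $2/3$, $3/4$ or $7/9$ \citep{kpw,ghodsi,hz}. Such a promise does not improve as the market grows. \citet{fst} therefore asked whether the unavoidable relative loss $\delta_n$ tends to zero, and \citet{ega} asked how quickly it can do so. The first question was recently answered by \citet{lin}, who showed that $\delta_n\to0$. On the second, \citet{fgc} proved that $\delta_n=\Omega(1/\log n)$.

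We prove the matching upper bound, so that
\[
\delta_n=\Theta(1/\log n).
\]
Equivalently, $2^{O(s)}$ agents suffice to bring the loss below $1/s$.

The difficulty is one of counting. With $2^{O(s)}$ agents, a pigeonhole argument can make many agents agree on only $O(s)$ bits. A valuation rounded to relative precision $1/s$ has about $s\log s$ relevant values, and the position of each change of value takes about $\log n$ bits to specify. We therefore cannot expect to find agents with nearly the same valuation.

Prices remove much of this complexity. We first ask for a fractional allocation that leaves a polylogarithmic number of bundles to spare. If one exists, we round it. If not, there are prices at which almost every bundle of every maximin partition is almost a cheapest acceptable bundle. Such a bundle cannot be rearranged to release a good, and as a result $O(s)$ values per agent suffice. We then combine the partitions of several agents into one partition in which every bundle is acceptable to many agents. This partition absorbs the error of a final rounding.

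\subsection*{Related Work}

\citet{fst} proved $\delta_n\ge n^{-4}$, and \citet{ega} improved this to $\Omega(1/\log^2n)$ before the bound of \citet{fgc}. The closest positive results are those of \citet{lin} and \citet{fga,fgb}, which concern markets with many agents. The algorithms of \citet{lin} run in polynomial time for every fixed loss and also cover chores, and their proof also distinguishes cases by the amount of slack. To our knowledge, no earlier upper bound matches $1/\log n$. A parallel line of work relaxes the number of bundles in the benchmark instead of its value \citep{agst,egb}.

Our method adapts the approach of \citet{snl} to matching with committees, which builds on \citet{nv}. They capture ordinal preferences by a fractional equilibrium, and then round it so that the mass of each relevant upper set moves by a small additive amount. In a large market this amount is a negligible change of rank. We apply the same plan to the ranking of goods. Our prices are anonymous and come from linear programming duality, so no fixed point is needed.

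Several tools come from earlier work. The rounding is that of \citet{bf} and \citet{kls}. Its use on prefixes of a sorted list comes from bin packing \citep{kk,epr}, and the rounding of small goods follows \citet{st}. We use the support reduction of \citet{es}, and we apply the Steinitz lemma as \citet{ew} do. Letting an exceptional agent choose from another agent's partition is the cut-and-choose argument, as in \citet{fst}. Finding bundles that many agents accept by counting is in the spirit of the results for few goods by \citet{hummel} and \citet{feige}.

\section{Model}

There are $n$ agents and a set $[m]=\{1,\dots,m\}$ of goods. Agent $i$ has a nonnegative additive valuation $v_i$. We write $(a,b]$ for $\{a+1,\dots,b\}$ and $x_+$ for $\max(x,0)$. Logarithms are to base two.

\subsection{The Maximin Share Gap}

\begin{definition}[MMS gap]
The maximin share $\MMS_i$ is the maximum, over partitions of the goods into $n$ bundles, of the smallest value of a bundle to agent $i$. The \emph{gap} $\delta_n$ is the infimum of all $\delta\ge 0$ such that every instance with $n$ agents has an allocation giving each agent $i$ at least $(1-\delta)\MMS_i$.
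\end{definition}

\begin{proposition}[\citealp{fgc}]\label{prop:lower}
There is a constant $c>0$ such that $\delta_n\ge c/\log n$ for all sufficiently large $n$.
\end{proposition}

Throughout, $s$ is a sufficiently large integer, $\eps=1/s$, and
\[
2^{c_0s}\le n\le 2^{s^2}
\]
for a sufficiently large constant $c_0$. The constants hidden in $O(\cdot)$ are absolute and do not depend on $c_0$. A quantity is \emph{modest} if it is at most $2^{(\log s)^{O(1)}}$.

\begin{assumption}\label{ass}
We have $m=2ns$ and $v_i(1)\ge\dots\ge v_i(m)$ for all $i$. Each agent has a partition of $[m]$ into $n$ bundles, her \emph{own bundles}, each worth exactly $1$ to her.
\end{assumption}

This assumption costs at most a factor $1-2\eps$. Agents with share zero can be given any valuation with a positive share, and if there is none the problem is trivial. Scale each share to $1$, and lower values until every bundle of a maximin partition is worth exactly $1$. Now sort each agent's values. An allocation of the sorted instance yields one of the original instance in which nobody is worse off \citep{bl}.

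Next, deal the goods after position $ns$ in round-robin order into $ns$ packets. Each such good is worth at most $\eps$, so each packet is worth at most $2\eps$. An agent can keep the first $ns$ goods in their bundles and add packets to each bundle until it is worth at least $1-2\eps$. No bundle uses more packet value than it lost, so the packets suffice. Treat the packets as goods, pad with worthless goods, and normalize and sort once more.

A good is \emph{large} for $i$ if $v_i(g)\ge\eps$ and \emph{small} otherwise. The large goods form a prefix $[m_i]$, and an own bundle contains at most $s$ of them.

\subsection{Demands}

Because all agents share one ranking, feasibility depends only on its upper sets $[t]$.

\begin{definition}[Demand]
A \emph{demand} is a multiset $B$ of goods. An element $g$ is read as a request for good $g$ or any earlier good, and $g$ is its \emph{deadline}. The \emph{profile} $N_B(t)$ counts the elements of $B$ in $[t]$. The value $v_i(B)$ counts elements with multiplicity.
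\end{definition}

\begin{lemma}\label{lem:real}
\begin{enumerate}
\item Suppose that the demands $B_i$ lie in $(a,a']$ and $\sum_iN_{B_i}(t)\le t-a$ for all $t\in(a,a']$. Then there are disjoint sets $S_i\subseteq(a,a']$ with $v(S_i)\ge v(B_i)$ for every nonincreasing $v$.
\item The demand with profile $\lceil\phi(t-a)_+\rceil$ is worth at least $\phi\,v_i((a,m])$ to $i$. The demand with profile $\lfloor\phi(t-a)_+\rfloor$ is worth at least $\phi\,v_i((a,m])-v_i(a+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), sort all elements and give good $a+k$ to the $k$th. For (2), use $v_i(B)=\sum_tN_B(t)\bigl(v_i(t)-v_i(t+1)\bigr)$ with $v_i(m+1)=0$.
\end{proof}

\section{Equilibrium Relaxation}

Call a demand \emph{acceptable} to $i$ if it has at most $sm$ elements and is worth at least $1-4\eps$ to her. Let $H=\lceil\log(sm)\rceil+1$ and $\kappa=10H^4$, so that $\kappa=O(s^8)$. This section establishes the following alternative and draws its consequences.

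\begin{theorem}\label{thm:alt}
Either some allocation gives every agent at least $1-4\eps$, or there are nonincreasing prices $w\colon[m]\to\mathbb R_{\ge0}$ with $w((\kappa,m])=n$ and the following property. If $\pi_i$ is the lowest price of a demand acceptable to $i$, then the numbers $X_i=n-(n-\kappa)\pi_i$ are nonnegative and $\sum_iX_i\le3\kappa n$.
\end{theorem}

\begin{remark}
The second case describes an approximate equilibrium with equal incomes. An own bundle costs about $1$ on average, and most agents can find nothing acceptable for noticeably less. The total excess of an average agent's bundles over her cheapest option is $O(\kappa)$, although she has $n$ bundles.
\end{remark}

\subsection*{Proof of Theorem~\ref{thm:alt}: Rounding Fractional Demands}

We use two rounding lemmas, both proved in Appendix~\ref{app:round}. The first is standard.

\begin{lemma}\label{lem:bf}
Consider finitely many lotteries over finitely many options. Each option carries a nonnegative vector whose entries sum to at most $\Delta$. One can choose an option from the support of each lottery so that every coordinate of the total is within $2\Delta$ of its expectation.
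\end{lemma}

The second rounds all upper sets downward at once, at the cost of leaving out a few agents.

\begin{lemma}\label{lem:oneside}
Suppose each agent has a lottery over demands with at most $sm$ elements. Then all but at most $\kappa$ agents can be given a demand from their supports so that, at every $t$, the total profile is at most the expected total profile of all the lotteries.
\end{lemma}

Suppose first that there are lotteries over acceptable demands with
\begin{equation}\label{eq:lp}
\sum_i\mathbb E\,N_{B_i}(t)\le(1-2\kappa/n)(t-\kappa)_+\qquad\text{for all }t.
\end{equation}
Apply Lemma~\ref{lem:oneside}. Give each agent who is left out the profile $\lceil2(t-\kappa)_+/n\rceil$, which is worth at least $2(n-\kappa)/n\ge1$. The total profile is zero for $t\le\kappa$ and at most $t$ afterwards, so Lemma~\ref{lem:real} gives the allocation.

If \eqref{eq:lp} is infeasible, separation gives multipliers $y_t\ge0$ such that the prices $w(g)=\sum_{t\ge g}y_t$ satisfy $\sum_i\pi_i>(1-2\kappa/n)\,w((\kappa,m])$. Each agent has $n-\kappa$ own bundles that avoid $[\kappa]$, so $(n-\kappa)\pi_i\le w((\kappa,m])$. Hence $w((\kappa,m])>0$, and we scale it to $n$. Then $X_i\ge0$ and $\sum_iX_i\le n^2-(n-\kappa)(n-2\kappa)\le3\kappa n$. \qed

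\subsection*{Regular Bundles}

From now on we assume the second case of Theorem~\ref{thm:alt}. Set
\[
W=\lceil\log^3s\rceil+1,\qquad \xi=s^{-3W-2},\qquad K=73s\kappa/\xi .
\]
The integer $K$ is modest. Let $z$ be the last good with $w(z)\ge1/(4s)$.

\begin{definition}[Regular bundle]
For each agent $i$, fix $n-\kappa$ own bundles that avoid $[\kappa]$. Such a bundle is \emph{regular} if $\pi_i\ge1/2$ and its price is at most $\pi_i+\xi$. All other own bundles are \emph{irregular}. The \emph{regular goods} of $i$ are the large goods in her regular bundles. Agent $i$ is \emph{typical} if $X_i\le6\kappa$.
\end{definition}

At least half of the agents are typical, and they have $\pi_i\ge1-6\kappa/n$. The next two lemmas are proved in Appendix~\ref{app:price}.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item A regular bundle costs at most $2$, and its large goods are worth more than $1-\eps$.
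\item If $\pi_i\ge1/2$ and $g$ is large for $i$, then $w(g)\ge v_i(g)/4$. In particular $m_i\le z$.
\item The average agent, and every typical agent, has at most $K$ irregular bundles. For a typical agent, all but at most $K$ goods of $[z]$ are regular.
\end{enumerate}
\end{lemma}

We henceforth discard the small goods of regular bundles. Let $\tau=\lceil s^{0.1}\rceil\eps$, and call a large good \emph{tiny} if its value is below $\tau$. The intervals $[A\eps,(A+1)\eps)$, for $A\in[s]$, are called \emph{bands}.

\begin{lemma}\label{lem:break}
Every agent $i$ with $\pi_i\ge1/2$ has \emph{breakpoints} $0=t_0<t_1<\dots<t_L=m_i$ with the following properties.
\begin{enumerate}
\item The values of the goods in each \emph{level} $(t_{\ell-1},t_\ell]$ lie in one band.
\item A regular bundle remains acceptable when each of its goods is replaced by the last good of its level.
\item $\sum_{\ell=1}^L\log(2/v_i(t_\ell))=O(s)$, and at most $s^{1/4}$ levels consist of tiny goods.
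\end{enumerate}
\end{lemma}

In particular $L=O(s)$, whereas plain geometric rounding gives about $s\log s$ levels. The saving comes from the prices. If the goods of a regular bundle were worth much less than other goods of nearly the same price, the agent could swap them for the better ones and use the gain to economize on one good. The result would be an acceptable demand costing less than $\pi_i$.

We write $b_i(t)$ for the last breakpoint of $i$ that is at most $t$, and $\lag_i(t)=t-b_i(t)$.

\section{From Prices to an Allocation}

We can now state our main result.

\begin{theorem}[Tight MMS gap]\label{thm:main}
There is a constant $C$ such that every instance with $n\ge2$ additive agents has an allocation giving each agent $i$ at least $(1-C/\log n)\MMS_i$. Consequently $\delta_n=\Theta(1/\log n)$.
\end{theorem}

Section~\ref{sec:desc} simplifies the partition of each typical agent. Section~\ref{sec:pop} combines several of these partitions into one whose bundles are all widely acceptable. Section~\ref{sec:abs} uses that partition to repair a random assignment of own bundles.

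\subsection{Short Descriptions}\label{sec:desc}

A \emph{package} is a pair $(B,\phi)$ consisting of a demand and a share $\phi\ge0$ of the small goods. Its \emph{worth} to $j$ is $v_j(B)+\bigl(\phi\,v_j((m_j,m])-\eps\bigr)_+$. By Lemma~\ref{lem:real}, an agent can obtain this worth from $B$ and the profile $\lfloor\phi(t-m_j)_+\rfloor$.

\begin{lemma}\label{lem:desc}
Every typical agent $j$ has $n$ packages, each worth at least $1-9\eps$ to her and each with at most $s$ elements, all in $[m_j]$. They satisfy the following.
\begin{enumerate}
\item Their total profile $N_j$ satisfies $N_j(t)\le\min\{t,\,b_j(t)+K\}$. Their shares sum to at most $1-\eps$ and belong to a fixed set of size $s^{O(1)}$.
\item All but at most $K$ packages are \emph{regular}. These have share zero, are acceptable, have value at most $1$, and use only breakpoints. Only $O(s)$ of them are distinct. Their total number of elements at $t_\ell$ is the number of regular goods in level $\ell$.
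\item The other packages have at most $K$ elements in total.
\item Every package consists of \emph{single} elements at no more than $2s^{0.9}$ distinct positions, and at most $s^{1/4}$ \emph{groups}. A group is a multiset $b+Y$, where $b$ is a breakpoint and $Y$ is a multiset of offsets in $[K]$. The list of offset multisets belongs to a fixed family of size $2^{O(s)}$. Regular packages have no groups.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:desc}. By (4), a package is described by $O(s)$ bits together with $O(s^{0.9})$ positions. It remains to draw these positions from a short list.

\subsection{A Popular Partition}\label{sec:pop}

For $t\le z$, let $\omega(t)$ be the largest power of two that is at most $\min\{1,w(t)\}$. The \emph{cost} of a set of positions is the sum of $\log(2/\omega(t))$ over the set.

\begin{theorem}\label{thm:pop}
There are a set $\Pi$ of typical agents with a common value $m_j=m^*$, a number $h\ge n\,2^{-O(s)}$, and packages $(R_1,\phi_1),\dots,(R_n,\phi_n)$ with the following properties.
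\begin{enumerate}
\item Each package is worth at least $1-9\eps$ to at least $h$ members of $\Pi$.
\item Each $R_k$ has at most $s$ elements, all in $[m^*]$. All but at most $K$ of them are acceptable to some typical agent. The shares sum to at most $1-\eps$, and the total profile satisfies $N^*(t)\le t$.
\item There is a set of \emph{cuts} in $[m^*]$, of cost $O(s)$, with the following property. If $t\in[m^*]$ is not a cut and $a$ is the last cut before $t$ (or $0$), then $N^*(t)\le a+(t-a)/4+3K$.
\end{enumerate}
\end{theorem}

The proof appears in Appendix~\ref{app:pop}, and its idea is as follows. Take one agent's packages and replace a few scaled-down copies of them by scaled-down copies from other agents. These agents are chosen so that the exchange is feasible wherever their breakpoints are concentrated. Wherever their breakpoints are spread out, the exchange creates slack. The slack lets us move deadlines forward to a common short list of positions. Only $2^{O(s)}$ packages can then occur, so most agents share each of theirs with many others.

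\subsection{Absorption}\label{sec:abs}

\begin{lemma}\label{lem:abs}
Given the packages of Theorem~\ref{thm:pop}, there is an allocation that gives every agent at least $1-9\eps$.
\end{lemma}

Each agent draws a random own bundle. By the Steinitz lemma, feasibility can be restored by replacing only $2^{O(s)}\sqrt n$ of these bundles with packages. Each package that is used goes to an agent who likes it, and her bundle passes to an agent who lost hers. Appendix~\ref{app:abs} gives the details.

Theorem~\ref{thm:main} now follows in three steps.
\begin{itemize}
\item For large $n$, take $s=\lfloor(\log n)/c_0\rfloor$ and impose Assumption~\ref{ass}. Smaller $n$ are covered by enlarging $C$.
\item Theorem~\ref{thm:alt} gives an allocation or prices. In the second case, Theorem~\ref{thm:pop} and Lemma~\ref{lem:abs} give an allocation.
\item Every agent receives at least $(1-2\eps)(1-9\eps)\ge1-11/s$ of her share. Proposition~\ref{prop:lower} supplies the lower bound.
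\end{itemize}

\section{Conclusion}

We have determined the order of the maximin share gap for additive goods. The fractional relaxation plays two roles in the proof. When it has slack, it can be rounded. When it has none, its prices limit how complicated the agents' bundles can be, and this is what keeps every counting argument within $O(s)$ bits.

The result is asymptotic. Our constants are very large, so it does not improve the known guarantees for markets of ordinary size, and we make no claim about running time. \citet{fgc} also prove an $\Omega(1/\log n)$ bound for chores, which we do not treat. A matching upper bound for chores and an efficient algorithm at the optimal rate are natural next questions.

\newpage
\begin{center}APPENDIX\end{center}
\appendix

\section{Rounding Lemmas}\label{app:round}

\subsection{Proof of Lemma~\ref{lem:bf}}

Start from the given probabilities. An option is \emph{floating} if its probability lies in $(0,1)$. A coordinate is \emph{active} if the entries of the floating options in it sum to more than $2\Delta$.

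Suppose there are $F$ floating options and some coordinate is active. Fewer than $F/2$ coordinates are active, and at most $F/2$ lotteries contain a floating option. So we can move the floating probabilities, preserving all active totals and all lottery sums, until one of them becomes integral.

When no coordinate is active, choose any option of positive probability in each lottery. The total in a coordinate changes only after it becomes inactive, and then by at most $2\Delta$. \qed

\subsection{Proof of Lemma~\ref{lem:oneside}}

Give every option its probability as weight, and let $R=8H^3$. For $0\le k\le H$, let $a_k(B)$ be the $2^k$th smallest element of $B$, or $\infty$ if there is none. Let $p_k$ be the first $t$ at which the options with $a_k\le t$ have weight at least $R$, or $\infty$ if there is none. Then $p_0\le\dots\le p_H=\infty$.

For each $k<H$, mark the options with $a_k<p_k$. If $p_k$ is finite, also mark options with $a_k=p_k$, splitting one if necessary, so that weight exactly $R$ is marked for this $k$. Replace all marked options by a null option. The null options have total weight at most $HR$, and:
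\begin{itemize}
\item an unmarked option has fewer than $2^k$ elements before $p_k$;
\item at every $t\ge p_{k-1}$, the expected total profile has decreased by at least $R2^{k-1}$.
\end{itemize}

For each $k\in[H]$ and each dyadic interval $J\subseteq[2^{H-1}]$, introduce a coordinate in which $B$ has the entry $|B\cap J\cap[p_{k-1},p_k)|/2^k$. A further coordinate counts null options. The entries of an option sum to at most $H^2$, so Lemma~\ref{lem:bf} gives errors of at most $2H^2$.

At most $HR+2H^2\le\kappa$ agents receive the null option. For $t<p_0$ the total profile is zero. For $t\in[p_{k-1},p_k)$, the prefix $[t]$ is a union of at most $H$ dyadic intervals. Its error is therefore at most $2H^3(2+\dots+2^k)\le R2^{k-1}$, which the decrease covers. \qed

\subsection{Counting Integer Vectors}

We will use the following estimate three times. For weights $a_\ell\in(0,1]$,
\begin{equation}\label{eq:count}
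\Bigl|\Bigl\{x\in\mathbb Z^d:\sum_\ell a_\ell|x_\ell|\le\rho\Bigr\}\Bigr|
\le e^{\rho/2}\prod_\ell\sum_{x\in\mathbb Z}e^{-a_\ell|x|/2}
\le e^{\rho/2}\prod_\ell\frac5{a_\ell}.
\end{equation}

\section{Consequences of the Prices}\label{app:price}

\subsection{Proof of Lemma~\ref{lem:reg}}

(1) The price is at most $n/(n-\kappa)+\xi\le2$. If the small goods of the bundle were worth at least $\eps$, some subset $S$ of them would have value in $[\eps,2\eps)$. The bundle is acceptable without $S$, so $w(S)\le\xi$. But $s$ copies of $S$ form an acceptable demand of price at most $s\xi<1/2$, a contradiction.

(2) The demand consisting of $\lceil1/v_i(g)\rceil\le2/v_i(g)$ copies of $g$ is acceptable, so it costs at least $1/2$.

(3) The $n-\kappa$ fixed bundles each cost at least $\pi_i$, and together they exceed $(n-\kappa)\pi_i$ by at most $X_i$. So if $\pi_i\ge1/2$, at most $X_i/\xi$ of them are irregular. If $\pi_i<1/2$, then $X_i>n/2$ and the same bound is trivial. Thus $i$ has at most $\kappa+X_i/\xi$ irregular bundles, which proves the first assertion.

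The large goods of a regular bundle form an acceptable demand and so cost at least $\pi_i$. Hence the goods in $(\kappa,m]$ that are not regular cost at most $X_i+\pi_iX_i/\xi\le3X_i/\xi$ in total. Each good of $[z]$ costs at least $1/(4s)$. For a typical agent, at most $\kappa+72s\kappa/\xi\le K$ goods of $[z]$ therefore fail to be regular. \qed

\subsection{Proof of Lemma~\ref{lem:break}}

We drop the index $i$. A band is \emph{live} if it contains the value of a regular good, and its \emph{price} $p$ is the price of its last good. Replacing one good of a regular bundle by the last good of its band keeps the bundle acceptable. So every regular good of the band has price in $[p,p+\xi]$.

We will group the live bands into \emph{classes} and give each class a number $\Delta\in[\eps,1]$. The \emph{top} of a class is its first regular good. For a regular good $g$, let $x_g$ be the value of the top of its class minus $v(g)$, and let $\Delta_g$ be the number of its class.

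\paragraph{Tiny goods.} Each live band below $\tau$ is a class, with $\Delta=\tau$. Let $B$ be a regular bundle with a tiny good $g'$. Delete $g'$ and replace every other tiny good by its top. The new demand costs at most $\pi+(s+1)\xi-1/(4s)<\pi$, so it is unacceptable and is worth less than $B$. Hence
\begin{equation}\label{eq:tiny}
\sum_{g\in B\text{ tiny}}x_g<v(g')+x_{g'}<\tau .
\end{equation}

\paragraph{Other goods.} For $0\le j\le W$, let $\xi_j=s^{-3j-2}$. Form \emph{$j$-classes} from the live bands above $\tau$ by joining consecutive live bands whose prices differ by at most $\xi_j$. The \emph{range} of a class is the interval of values from the top of the next class, or from $0$ if there is none, up to its own top. The ranges for $j$ refine those for $j-1$.

\begin{claim}\label{cl:rigid}
Let $j\ge1$, and measure $x_g$ with respect to $j$-classes. Let $g'$ be a non-tiny good of a regular bundle $B$, and let $\Delta$ be the length of the range of its $(j-1)$-class. Then $3\eps+\sum_{g\in B\text{ non-tiny}}x_g<\Delta$.
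\end{claim}
\begin{proof}
Replace each non-tiny $g\ne g'$ by the top of its $j$-class. This adds at most $s(s\xi_j+\xi)$ to the price. Replace $g'$ by the top of the next $(j-1)$-class, or delete it if there is none. This saves at least $\xi_{j-1}-\xi$.

Since $\xi\le\xi_j$ and $\xi_{j-1}=s^3\xi_j$, the new demand costs less than $\pi$. So it is worth less than $1-4\eps<v(B)-3\eps$. Rearranging and adding $x_{g'}$ to both sides gives the claim.
\end{proof}

In particular, all ranges with $j<W$ are longer than $3\eps$. For a fixed value $y$, the range containing $y$ can therefore shrink by more than half for at most $\log s$ indices $j\in[W-1]$. Let $Y_j$ be the set of $y\in[\tau,1]$ for which this happens at step $j$. By averaging, some $j\in[W-1]$ satisfies
\begin{equation}\label{eq:bad}
\int_{Y_j}\frac{dy}y\le\frac{\log^2s}{W-1}\le\frac1{\log s}.
\end{equation}
Use these $j$-classes, and let $\Delta$ be the length of the enclosing $(j-1)$-range. By \eqref{eq:tiny} and Claim~\ref{cl:rigid}, every regular bundle satisfies
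\begin{equation}\label{eq:budget}
\sum_{g\in B}\bigl(v(g)+x_g/\Delta_g\bigr)\le3 .
\end{equation}

\paragraph{Breakpoints.} For a class whose top has value $y_0$, define
\[
\lambda(y)=\eps\bigl(y+(y_0-y)/\Delta\bigr),\qquad y_{u+1}=y_u-\lambda(y_u).
\]
Keep those $y_u$, $u\ge1$, that lie in the band of the class if it is tiny. Otherwise keep those that lie in its range and are at least $\tau$. Also keep all multiples of $\eps$ in $[\eps,1]$. For each kept number $y$, the last good of value at least $y$, if any, is a breakpoint.

Property (1) is immediate. Since $\lambda$ is nonincreasing in $y$, moving a regular good to the end of its level loses at most $\lambda(v(g))$. By \eqref{eq:budget} a regular bundle loses at most $3\eps$, which proves (2).

For (3), the multiples of $\eps$ contribute $\sum_A\log(2s/A)=O(s)$. For any other kept number we have $\lambda(y_{u+1})\le2\lambda(y_u)$ and $y_u\le y_{u+1}+2\eps\le3y_{u+1}$. Hence
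\[
1\le2\int_{y_{u+1}}^{y_u}\frac{dy}{\lambda(y)},\qquad
\log\frac2{y_{u+1}}\le2\int_{y_{u+1}}^{y_u}\frac{\log(6/y)}{\lambda(y)}\,dy .
\]
There are three kinds of class.
\begin{itemize}
\item A tiny class has at most $2\int_0^\eps\frac{dx}{\eps(\eps+x/\tau)}=O(s^{0.1}\log s)$ kept numbers. There are therefore $O(s^{0.2}\log s)\le s^{1/4}$ tiny levels, and they contribute $o(s)$.
\item For ranges shorter than $\Delta/2$, use $\lambda(y)\ge\eps y$. By \eqref{eq:bad} they contribute $O(s)$ in total.
\item For a range $I$ of length at least $\Delta/2$, use $\lambda(y)\ge2\eps\sqrt{y(y_0-y)/\Delta}$. The function $\psi(y)=\log(6/y)/\sqrt y$ decreases and $\sqrt{\Delta/(y_0-y)}$ increases. Chebyshev's integral inequality bounds the integral of their product over $I$ by $2\sqrt{\Delta/|I|}\int_I\psi\le3\int_I\psi$. These classes contribute at most $3s\int_0^1\psi=O(s)$. \qed
\end{itemize}

\section{Proof of Lemma~\ref{lem:desc}}\label{app:desc}

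\paragraph{Regular packages.} Move every regular good to the end of its level. Each regular bundle becomes a vector $c$ of level counts with $\sum_\ell v_j(t_\ell)c_\ell\le1$.

Suppose $M$ distinct vectors occur. By \eqref{eq:count} and Lemma~\ref{lem:break}, their $2^M$ subsets have at most $(M+1)e^{M/2}2^{O(s)}$ different pairs of cardinality and sum. If $M$ exceeds a suitable multiple of $s$, two different subsets agree in both. After cancelling common members, they are disjoint. Replace one subset by the other repeatedly until some vector disappears. This preserves the number of vectors and their sum, so we can reach $M=O(s)$.

A bundle has at most $s^{0.9}$ non-tiny goods and meets at most $s^{1/4}$ tiny levels. Thus (2) holds, and so does (4) for regular packages.

\paragraph{Shares.} Suppose the small goods of an irregular bundle are worth $\sigma$. If $\sigma\le\eps$, its share is zero. Otherwise its share is $(1-\eps)\sigma/v_j((m_j,m])$, rounded down to a power of $1-\eps$. There are $O(s\log n)$ possible shares, their sum is at most $1-\eps$, and the bundle loses at most $3\eps$.

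\paragraph{Irregular packages.} There are at most $K$ large goods in irregular bundles, which gives (3). The non-tiny ones keep their positions and are single elements. We now choose deadlines for the tiny ones, always within their own levels.

Fix a tiny level $(b,b']$, and put $f(g)=\lfloor(v_j(b+1)-v_j(g))/\eps^2\rfloor<s$. For each $0\le k\le\lceil\log s\rceil$, split the irregular goods of the level into consecutive runs of $4^k$, and \emph{select} one good from each full run. A selected good $g$ is postponed to the last good $g'$ of the level with $f(g')<f(g)+2^k$. A good selected several times takes its latest deadline.

A selection costs its bundle less than $2^k\eps^2\le2\eps$. Under uniformly random selections, a bundle's expected total cost over all levels is at most $s\sum_k4^{-k}2^k\eps^2\le2\eps$. By Lemma~\ref{lem:bf}, with one coordinate per bundle, there is a choice in which every bundle loses at most $6\eps$. Deadlines will only move earlier from now on, so every package is worth at least $1-9\eps$.

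For $b<t<b'$, define
\[
\rho(t)=\max_k\ 4^{-k}\,\bigl|\{g\in(b,t]:f(g)>f(t+1)-2^k\}\bigr| .
\]
The set in this formula is an interval. Its regular goods, and its goods selected for $k$, have deadlines after $t$. Hence the total profile at $t$ is at most $t-\rho(t)+2$, and it is also at most $t$.

Tiny goods with deadline $b'$ are single elements. The remaining tiny goods of a bundle in this level form a group, and we change their deadlines as follows.
\begin{itemize}
\item A deadline in $[b+K,b')$ becomes $b+K$. The profile on this interval is at most $b+K$, so it stays feasible.
\item For a deadline $t<b+K$, let $2^{e(t)}$ be the largest power of two that is at most $\max\{1,\rho(t)-1\}$. Move the deadline to $b+1+2^{e(t)}\lfloor(t-b-1)/2^{e(t)}\rfloor$.
\end{itemize}
To check the second change at a position $x$, let $t>x$ be the last deadline that moved into $[x]$. It moved by at most $\rho(t)-2$, so the new profile at $x$ is at most $t-\rho(t)+2\le x$. This proves $N_j(t)\le t$. Only irregular goods can have deadlines strictly inside a level, so $N_j(t)\le b_j(t)+K$.

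\paragraph{Encoding the offsets.} Fix a bundle and a tiny level. Let $u_1\le u_2\le\dots$ be its deadlines of the second kind before they were moved, and set $u_0=b$ and $e_0=0$. Put $e_i=e(u_i)$ and $d_i=1+f(u_i+1)-f(u_{i-1}+1)$. Choosing $k$ in the definition of $\rho$ gives
\[
\rho(u_i)\ge\frac{u_i-u_{i-1}}{4d_i^2},\qquad
\rho(u_i)\ge\frac{\rho(u_{i-1})}{16d_i^2}\quad(i\ge2).
\]
For the first bound take $2^k\in[d_i,2d_i)$. For the second, if $k'$ attains the maximum at $u_{i-1}$, take the least $k$ with $2^k\ge2^{k'}+d_i-1$, or the largest available $k$ if there is none.

Also $\rho(u_i)/4\le2^{e_i}\le\max\{1,\rho(u_i)\}$. It follows that $2^{e_{i-1}}\le64d_i^22^{e_i}$ and that consecutive new offsets differ by $O(d_i^22^{e_i})$. Given $e_i$ and the previous offset, the next offset thus takes $O(1+\log d_i)$ bits in a self-delimiting code.

The exponents lie in $[0,\log K]$ and decrease by $O(1+\log d_i)$ at step $i$. Writing their changes in unary therefore takes $O(\log K+\sum_i(1+\log d_i))$ bits. Another $O(\log s)$ bits give the numbers of deadlines of the two kinds.

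Finally we sum over the at most $s^{1/4}$ tiny levels. For a good in the band $[A\eps,(A+1)\eps)$, use $\log d_i\le d_i/A^3+3A$. The numbers $A$ sum to at most $s$ over the bundle. Within one band, $\sum_i(d_i-1)\le s$. The whole code therefore has length $O(s)$. It can be decoded without knowing the agent, which proves (4). \qed

\section{Proof of Theorem~\ref{thm:pop}}\label{app:pop}

Let $P=100K$. Given an integer $D\ge P^3$, the \emph{copy} of a typical agent $j$ contains $\lfloor\nu/D\rfloor$ instances of each regular package that she has $\nu$ times. Let $C_j$ be its total profile. Only $O(s)$ distinct packages are rounded, and at most $K$ large goods are not regular, so
\begin{equation}\label{eq:copy}
b_j(t)/D-s^3\le C_j(t)\le b_j(t)/D .
\end{equation}
The copy has no element in a level of length less than $D$.

\subsection{Choosing the Agents}

\begin{claim}\label{cl:cluster}
There are a modest $D\ge P^3$ and a set $\Pi$ of at least $n2^{-O(s)}$ typical agents with the following properties. All members have the same $m_j=m^*$, and their copies contain the same number of packages. Moreover, suppose that $r\in\Pi$, that $\lag_r(t)<D/P$, and that more than half of the members have lag less than $PD$ at $t\in[m^*]$. Then $C_j(t)\le C_r(t)$ for all $j\in\Pi$.
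\end{claim}

\begin{proof}
We restrict the set of typical agents in three stages.

\emph{Scale.} Consider $D=P^{3i}$ for $1\le i\le\lceil\log P\rceil$. Call a level \emph{borderline} if its length lies in $[D/P,2PD]$. These intervals are disjoint for different $i$, so each agent has a choice of $D$ with $O(s/\log P)$ borderline levels. Keep the agents who make the most common choice.

For an offset $0\le o<D$, call $\Gamma(t)=\lfloor(t+o)/D\rfloor$ the \emph{granule} of $t$. For a random $o$ and a fixed agent, with probability at least $1-(L+1)/P\ge1/2$ we have
\begin{equation}\label{eq:offset}
\Gamma(t_\ell)=\Gamma(t_\ell+D/P)\qquad\text{for }0\le\ell\le L .
\end{equation}
Fix an offset that works for at least half of the remaining agents, and keep those.

\emph{State.} An agent's state consists of $L$, $m_j$, the number of packages in her copy, the values $v_j(t_\ell)$ rounded down to powers of two, and the integers $E_\ell=\Gamma(t_\ell)-C_j(t_\ell)$.

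We have $m_j\in[z-K,z]$, and the copy has $n/D-O(s)$ packages. The rounded values form a monotone sequence, so they too have a modest number of possibilities. Let $\theta_\ell\ge0$ be the length of level $\ell$ divided by $D$, minus the number of elements of the copy in that level. Then $|E_\ell-E_{\ell-1}|\le1+\theta_\ell$. Since each package has value at most $1$, we have $\sum_\ell v_j(t_\ell)\theta_\ell\le K/D+O(s)$. By \eqref{eq:count} and Lemma~\ref{lem:break}, there are $2^{O(s)}$ states. Keep the agents with the most common one.

\emph{Patterns.} The \emph{block} of $t$ is $\lfloor\Gamma(t)/P\rfloor$. \emph{Window} $\beta$ is the union of blocks $\beta-1$ and $\beta$. An agent's \emph{pattern} in a window lists each granule of the window that contains one of her breakpoints, together with the largest index of a breakpoint in that granule. If there is exactly one entry, we omit the granule and record only the index. The \emph{last index} of a nonempty pattern is the largest index in it.

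Suppose that in some window more than half of the current agents have a nonempty pattern, and the agents do not all have the same one. We then \emph{fix} the window by keeping the agents with one nonempty pattern, chosen as follows.

The last index $\ell$ lies between the last indices of the nearest fixed windows on the two sides, where we use $0$ and $L$ if there is no such window. Let $\mu$ be one plus the distance from $\ell$ to the nearer of these two numbers. Give a pattern with one entry the weight $\mu^{-2}$. Give a pattern with $e\ge2$ entries the weight $\mu^{-2}(4P(L+1))^{-e}$. There are at most $(2P(L+1))^e$ patterns with $e$ entries, so the weights sum to less than $6$. Hence some pattern is held by a fraction of the agents that is at least $1/12$ of its weight. We keep these agents and repeat.

We bound the total loss by looking at any surviving agent.
\begin{itemize}
\item Each breakpoint lies in two windows, so there are at most $2(L+1)$ steps.
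\item A step with $\mu>1$ splits an interval of indices into parts of lengths $a,b\ge1$, and $\mu=1+\min(a,b)$. The function $F(a)=4^a/(4a)\ge1$ satisfies $F(a)F(b)\mu\le F(a+b)$. So the product of all the numbers $\mu$ is at most $4^L$.
\item By \eqref{eq:offset}, any two consecutive entries of a pattern are separated by a borderline level inside the window. Each level lies inside at most two windows. So the patterns with at least two entries have $O(s/\log P)$ entries in total.
\end{itemize}
The surviving set $\Pi$ therefore has at least $n2^{-O(s)}$ members.

Now let $r$ and $t$ be as in the claim, and let $\beta$ be the block of $t$. More than half of the members have a breakpoint in window $\beta$, so all members have the same pattern there. By \eqref{eq:offset}, $b_r(t)$ lies in granule $\Gamma(t)$. Let $\ell$ be the largest index of a breakpoint of $r$ in that granule. A copy's profile takes the same value at all breakpoints of one granule, so $C_r(t)=\Gamma(t)-E_\ell$.

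If the pattern has several entries, $j$ has the same entry for granule $\Gamma(t)$, and so $C_j(t)\le\Gamma(t)-E_\ell$. Suppose it has one entry. If $j$ has a breakpoint in the window at or before $t$, then her granule is at most $\Gamma(t)$ and the same inequality holds. Otherwise $\lag_j(t)\ge PD$, and \eqref{eq:copy} gives $C_j(t)\le t/D-P\le C_r(t)$.
\end{proof}

\subsection{A Common List of Positions}

Let $\gamma(t)$ be the largest number such that at least half of the members of $\Pi$ have lag at least $\gamma(t)$ at $t$. More than half of them then have lag at most $\gamma(t)$. Call $t\in[m^*]$ \emph{tight} if $\gamma(t)<PD$.

Partition $[m^*]$ into \emph{cells}. Each tight position is a cell. The other cells are the maximal dyadic intervals $I\subseteq[m^*]$ such that $\gamma(t)\ge\max\{PD,4D|I|\}$ for all $t\in I$.

The number of cells is modest. To see this, consider a dyadic interval of length $2^k$ that contains a position with $\gamma<PD2^k$. For more than half of the members, it meets the $PD2^k$ positions starting at one of their breakpoints. By double counting, there are at most $2(L+1)(PD+2)$ such intervals for each $k$. Every tight cell is such an interval. The dyadic parent of any other cell is such an interval or extends past $m^*$. So there are $O(LPD\log m)$ cells.

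Each member now \emph{publishes} her packages after two changes.
\begin{enumerate}
\item If a group is based at $b$ and $(b,b+K]$ contains no tight position, its elements become single elements at $b+1$.
\item Every single element moves to the first position of its cell.
\end{enumerate}
Deadlines only move earlier, so each package is still worth at least $1-9\eps$ to its publisher. The remaining groups are based within distance $K$ of a tight position. By Lemma~\ref{lem:desc}, a published package is thus described by $O(s)$ bits and $O(s^{0.9})$ positions, with multiplicities, from a list of modest length. All published packages therefore lie in a family $\mathcal F$ of size $2^{O(s)}$.

Let $h=\lfloor|\Pi|/(10|\mathcal F|)\rfloor$. Call a member \emph{popular} if each package that she publishes is published by at least $h$ members. At most $h|\mathcal F|\le|\Pi|/10$ members are not popular.

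\subsection{Exchanging Copies}

Fix a popular member $r$, and draw $q=s^3$ popular members $j_1,\dots,j_q$ independently and uniformly. For each $t$, the probability that all of them have lag less than $\gamma(t)$ is at most $0.6^q<1/m$. Fix a draw in which this happens for no $t\in[m^*]$.

From the packages of $r$, remove $q$ instances of her copy, which is possible because $q\le D/4$. Insert the copies of $j_1,\dots,j_q$. There are still $n$ packages, and we let $(R_k,\phi_k)$ be their published versions. Property (1) holds by popularity. All of (2) except the profile bound follows from Lemma~\ref{lem:desc}.

Before publication the total profile is $N=N_r+\sum_{u}(C_{j_u}-C_r)$. By Lemma~\ref{lem:desc}(1) and \eqref{eq:copy},
\begin{align*}
N(t)&\le t-\lag_r(t)+K+\frac1D\sum_{u}\bigl(\lag_r(t)-\lag_{j_u}(t)\bigr)+qs^3\\
&\le t-\tfrac34\lag_r(t)-\gamma(t)/D+2K .
\end{align*}
At a tight position we have $N(t)\le t$. If $\lag_r(t)\ge D/P$, this follows from the display. Otherwise it follows from Claim~\ref{cl:cluster} and $N_r(t)\le t$.

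The first publication step raises the profile by at most $K$, and only at positions that are not tight. The resulting profile $N_1$ is thus at most $t$ at tight positions, and everywhere it satisfies
\begin{equation}\label{eq:N1}
N_1(t)\le t-\tfrac34\lag_r(t)-\gamma(t)/D+3K .
\end{equation}
After the second step, $N^*(t)\le N_1(\bar t)$, where $\bar t$ is the last position of the cell $I$ containing $t$. If $I$ is tight, then $\bar t=t$ and $N^*(t)\le t$. Otherwise $\gamma(\bar t)/D\ge\max\{P,4|I|\}\ge|I|+3K$, so
\begin{equation}\label{eq:cell}
N^*(t)\le\bar t-|I|<t .
\end{equation}
This completes (2).

For (3), take each cell that contains a breakpoint of $r$. Place one cut at its last position and one just before its first position, omitting position $0$. If $\omega$ is constant between these two cuts, Lemma~\ref{lem:reg}(2) lets us charge their cost to the breakpoint. The other such cells number $O(\log s)$ and cost $O(\log s)$ each. The total cost is $O(s)$ by Lemma~\ref{lem:break}.

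Let $t$ not be a cut, and let $a$ be the last cut before it, or $0$. If the cell of $t$ contains a breakpoint of $r$, then it is not a singleton and \eqref{eq:cell} gives $N^*(t)\le a$. Otherwise $\lag_r(\bar t)\ge\lag_r(t)\ge t-a$ and $\bar t-t\le\gamma(\bar t)/D$. Applying \eqref{eq:N1} at $\bar t$ gives $N^*(t)\le t-\frac34(t-a)+3K$, as required. \qed

\section{Proof of Lemma~\ref{lem:abs}}\label{app:abs}

We use the Steinitz lemma in the following form \citep{gs}. In any $d$-dimensional normed space, vectors of norm at most $1$ that sum to zero can be ordered so that every partial sum has norm at most $d$.

\paragraph{Segments.} Cut $[m^*]$ at $m^*$ and at every position after which $\omega$ decreases. Within each resulting interval, scan from the left and cut as soon as at least $n/4$ agents have had a breakpoint since the last cut. A breakpoint $t$ of agent $i$ has $\omega(t)\ge v_i(t)/8$. By Lemma~\ref{lem:break} and averaging over the agents, these cuts have cost $O(s)$. Add the cuts of Theorem~\ref{thm:pop}, whose inequality (3) remains true when more cuts are added.

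The cuts divide $[m^*]$ into $d=O(s)$ \emph{segments}, on each of which $\omega$ is a constant $\omega_\ell$. Give $\mathbb R^d$ the norm $\sum_\ell\omega_\ell|x_\ell|$. Since $\prod_\ell5/\omega_\ell=2^{O(s)}$, inequality \eqref{eq:count} shows that the number $G$ of integer vectors of norm at most $4d$ is $2^{O(s)}$.

We will assign each element to a segment and cap its deadline at the end of that segment. For a position $t$ that is not a cut, in a segment $(a,a']$, the \emph{load} at $t$ is the number of elements assigned to that segment with deadline at most $t$.

\paragraph{Placing the packages.} Sort the elements of $R_1,\dots,R_n$ by deadline and assign the $k$th to the segment of good $k$. Let $y_i\in\mathbb Z^d$ count the elements of $R_i$ in each segment. If $c$ is the vector of segment lengths, then $\sum_iy_i\le c$. The load of all packages at $t$ is $(N^*(t)-a)_+$, which is at most
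\begin{equation}\label{eq:loadR}
\min\{t-a,\ (t-a)/4+3K\}.
\end{equation}

All but at most $3K$ of the vectors $y_i$ have norm at most $2$. Indeed, the sorting turns the demands into disjoint sets of goods. At least $n-K-\kappa$ of these sets avoid $[\kappa]$ and are acceptable to a typical agent, so each of them costs at least $1-6\kappa/n$. Their total price is at most $n$, so at most $K+7\kappa$ of them cost more than $2$.

\paragraph{Random bundles.} Each agent draws one of her own bundles, uniformly and independently. The draw \emph{fails} if the bundle is irregular or has a large good after $m^*$. The expected number of failures is at most $2K$, because $m_i\le z\le m^*+K$ whenever $i$ has a regular bundle.

In a successful draw, each good is assigned to its own segment, and its deadline is the end of its level. Let $x_i$ count these goods by segment. Then $x_i$ has norm at most $2$, and $\mathbb E\sum_ix_i\le c$. Fewer than $n/4$ agents have a breakpoint in $(a,t]$ when $t$ is not a cut, so the expected load at $t$ is at most $(t-a)/4$.

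Let $Z=\lceil s^3\sqrt n\rceil$. Each agent contributes at most $s$ to each of these counts. By Hoeffding's inequality, with probability at least $3/4$ no load, segment total or number of failures exceeds its expectation by more than $Z$. Assume this event.

Let $U_0$ consist of the agents whose draws fail, the agents $i$ with $\|y_i\|>2$, and the holders of the $Z+3K$ earliest deadlines in each segment. Then $|U_0|\le u_0:=(d+1)Z+(3d+5)K$. The agents outside $U_0$ satisfy $\sum_{i\notin U_0}x_i\le c$, and their load at $t$ is at most
\begin{equation}\label{eq:loadB}
\bigl((t-a)/4-3K\bigr)_+ .
\end{equation}

\begin{claim}\label{cl:stein}
There is a set $U\supseteq U_0$ of at most $u:=(1+sG)u_0=2^{O(s)}\sqrt n$ agents with $\sum_{i\notin U}x_i+\sum_{i\in U}y_i\le c$.
\end{claim}
\begin{proof}
Form a list from the following vectors:
\begin{itemize}
\item $x_i-y_i$ for each $i\notin U_0$;
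\item at most $su_0$ \emph{marked} negative coordinate vectors summing to $-\sum_{i\in U_0}y_i$;
\item negative coordinate vectors summing to $-(c-\sum_iy_i)$;
\item positive coordinate vectors summing to $c-\sum_{i\notin U_0}x_i$.
\end{itemize}
The list sums to zero and all norms are at most $4$. Partition it into minimal zero-sum sublists. In a Steinitz order, the nonempty partial sums of such a sublist are distinct integer vectors of norm at most $4d$. So each sublist has length at most $G$.

Add to $U_0$ all agents whose vectors share a sublist with a marked vector. The other sublists sum to zero, which gives $\sum_{i\notin U}(x_i-y_i)\le c-\sum_iy_i$.
\end{proof}

\paragraph{Helpers.} Call $i$ \emph{tail-rich} if $v_i((m^*,m])>\eps n$. Call a good \emph{early} if it is among the first $2su+12K$ goods of its segment. A member $j\in\Pi$ is a \emph{helper} for $i$ if all of the following hold:
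\begin{itemize}
\item the package $(R_i,\phi_i)$ is worth at least $1-9\eps$ to $j$;
\item the bundle drawn by $j$ is regular and contains no early good;
\item that bundle is worth at least $1-3\eps$ to $i$.
\end{itemize}

Suppose $i$ is not tail-rich, and let $j\in\Pi$. The regular bundles of $j$ cover all but at most $K$ goods of $[m^*]$, and each is worth at most $s$ to $i$. Those without early goods are therefore worth at least
\[
(1-\eps)n-K-sd(2su+12K)\ge(1-2\eps)n
\]
to $i$, where the inequality holds for large $c_0$. Hence at least $n/s^2$ of them are worth at least $1-3\eps$ to $i$.

At least $h$ members meet the first condition. Each of them independently meets the other two with probability at least $1/s^2$. By a Chernoff bound, with probability at least $1-n\exp(-h/(8s^2))\ge3/4$, every agent who is not tail-rich has at least $h/(2s^2)$ helpers. For large $c_0$ this number is at least $2u$, because $h\ge n2^{-O(s)}$ and $u=2^{O(s)}\sqrt n$.

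Fix a draw in which both this event and the earlier one hold. Assign distinct helpers outside $U$ to the agents of $U$ who are not tail-rich.

\paragraph{The allocation.} There are four kinds of agent.
\begin{itemize}
\item A tail-rich agent in $U$ receives the share $2/(\eps n)$ of $(m^*,m]$. By Lemma~\ref{lem:real}(2), she gets value at least $1$.
\item Any other $i\in U$ receives the bundle drawn by her helper. The deadline of each of its goods is now the good itself, so she gets at least $1-3\eps$.
\item The helper assigned to $i$ receives $(R_i,\phi_i)$, which is worth at least $1-9\eps$ to her.
\item Every other agent keeps her draw. By Lemma~\ref{lem:break} she gets at least $1-4\eps$.
\end{itemize}

It remains to check feasibility. The shares of $(m^*,m]$ sum to at most $1-\eps+2u/(\eps n)\le1$. The segment totals are feasible by Claim~\ref{cl:stein}.

Before the helpers' deadlines are changed, \eqref{eq:loadR} and \eqref{eq:loadB} bound the load at $t$ by $t-a$ when $t-a\le12K$, and by $(t-a)/2$ otherwise. The change adds at most $su$ to the load, and only where $t-a>2su+12K$. So every load is at most $t-a$. Applying Lemma~\ref{lem:real} to each segment and to $(m^*,m]$ gives disjoint bundles with the stated values. Any goods left over may be assigned arbitrarily. \qed

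\end{document}
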